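# The 2-groups that contain a difference set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group of order $4^m$ contains a Hadamard difference set if and only if it has no cyclic or dihedral quotient of order $2^{m+2}$. Thus the necessary conditions of Turyn (1965) and Dillon (1985) are sufficient. This determines all finite 2-groups that contain a nontrivial difference set. The proof is constructive and uses no computation.

## 1. Introduction

A subset $D$ of a finite group $G$ is a *difference set* if all nonidentity elements have the same number of representations $xy^{-1}$ with $x,y\in D$. It is *nontrivial* if $1<|D|<|G|-1$. The central problem of the subject is to decide which groups contain one.

Nonexistence is usually proved by pushing a putative difference set to quotients. Kajiura and Matsumoto [10] recently extended this method to coset spaces, and used it to exclude the last six groups of order 120. It is much harder to show that a list of such obstructions is complete for a large class of groups. We do this for all finite 2-groups.

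Write $(\sum h_gg)^*=\sum h_gg^{-1}$. A *Hadamard difference set* in $G$ is the set where the coefficient is $-1$ in an element $h\in\mathbb Z[G]$ that has all coefficients $\pm1$ and satisfies
$$hh^*=|G|.$$
By a theorem of Mann [13], every nontrivial difference set in a 2-group is Hadamard, and the group has order $4^m$ with $m\ge2$.

### Previous results

Let $|G|=4^m$.

* There is no Hadamard difference set if $G$ has a quotient of order $2^{m+2}$ that is cyclic (Turyn [14]) or dihedral (Dillon [5]).
* For abelian $G$, Turyn's condition is sufficient (Kraemer [11], following Davis [2]).
* There is one if $G$ has a normal elementary abelian subgroup of order $2^m$ (Drisko [6]). More generally, it suffices to have a normal abelian subgroup of index $2^r$, rank $r$ and exponent at most $2^{m-r+1}$, where $2\le r\le m$ (Applebaum et al. [1]).
* Particular groups of high exponent are treated in [3, 12].
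* The conditions of Turyn and Dillon are sufficient when $|G|\le256$. Order 256, with its 56,092 groups, took ten years of collaborative work and computation [1].

Applebaum et al. ask whether the two conditions are always sufficient, and record that they disagree among themselves about the answer [1, §1]. We show that the answer is yes.

**Theorem 1.** *A group of order $4^m$, $m\ge1$, contains a Hadamard difference set if and only if it has no cyclic or dihedral quotient of order $2^{m+2}$.*

**Corollary 2.** *A finite 2-group contains a nontrivial difference set if and only if it has order $4^m$ with $m\ge2$ and has no cyclic or dihedral quotient of order $2^{m+2}$.*

### Method

We decompose $\mathbb Q[G]$ by central idempotents and solve the equation on each component, using disjoint supports. A *central* Klein four-subgroup splits a component in two, as in the recursion of Davis and Jedwab [4]. The main new observation is that a *noncentral* normal four-subgroup solves a component outright, by a noncommutative Golay construction (Lemma 4).

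These two steps settle the groups of small exponent (§4). Groups of large exponent have a rigid structure (§3), which reduces the choice of supports to a tiling problem in a cyclic or dihedral group (§§5–6).

### Conventions

All groups are finite 2-groups. We write $o(g)$ for the order of $g$, $E'$ for the derived subgroup of $E$, and $\widehat S$ for the sum of the elements of a set $S$. A bound $\exp E\le2^{-1}$ means $E=1$. A *four-group* is a group $C_2\times C_2$.

The groups *of maximal class* are the nonabelian dihedral, semidihedral and generalized quaternion groups. Each has centre of order 2 and contains a nonabelian subgroup of order 8 with the same centre. Its proper quotients of order at least 8 are dihedral.

We use the following standard facts; see [8, §5.4] for the first two.

* **(G1)** A noncyclic group with a cyclic subgroup of index 2 has a characteristic four-subgroup or is of maximal class.
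* **(G2)** A group with no normal four-subgroup is cyclic or of maximal class.
* **(G3)** A group of order 16 has an abelian subgroup of index 2.

If $V$ is a normal four-subgroup of $E$, then $|E:C_E(V)|\le2$, so every square centralizes $V$. In this case every central involution $z$ lies in some normal four-subgroup. Indeed, if $z\notin V$, take the group generated by $z$ and a central involution of $E$ lying in $V$.

## 2. Group ring tools

Let $z$ be a central involution of $E$. Call $T\subseteq E$ **$z$-flat** if $T=S\sqcup zS$ for a set $S$ such that
$$\widehat S\,\widehat S^*=|S|\quad\text{in }\mathbb Q[E]/(1+z).$$
In this algebra $z=-1$, so choosing $S$ amounts to choosing signs. Left translates of flat sets are flat, and a flat set in a subgroup containing $z$ is flat in $E$. Groups that are themselves flat are the Hadamard groups of Ito [9]. We use the same letter for $z$ and its images in quotients.

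**Lemma 3.** *Let $V=\langle z,a\rangle$ be a central four-subgroup of $E$. Let $T_1,T_2$ be disjoint unions of cosets of $V$ with $|T_1|=|T_2|$. If $T_1/\langle a\rangle$ is $z$-flat in $E/\langle a\rangle$ and $T_2/\langle az\rangle$ is $z$-flat in $E/\langle az\rangle$, then $T_1\cup T_2$ is $z$-flat.*

*Proof.* Choose representatives $S_1,S_2\subseteq E$ for the two witnessing sets, and put $S=\langle a\rangle S_1\cup\langle az\rangle S_2$. Then $\widehat S=(1+a)\widehat S_1+(1-a)\widehat S_2$. Hence
$$\widehat S\,\widehat S^*=2(1+a)|S_1|+2(1-a)|S_2|=|S|.\qquad\square$$

**Lemma 4.** *Let $V=\langle z,a\rangle$ be a noncentral normal four-subgroup of $E$, and let $\theta:E\to\{\pm1\}$ be the character with kernel $C_E(V)$. Let $V\le C\trianglelefteq E$, and let $1,s,t,st$ be distinct modulo $C$. Suppose that $\theta$ is nontrivial on $C$, or that $\theta(s)=\theta(t)=-1$. Then $T=\{1,s,t,st\}C$ is $z$-flat.*

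*Proof.* We first find a factorization
$$T=\{1,p\}\{1,g_1\}\cdots\{1,g_n\}\,V\,\{1,q\},\qquad \theta(p)=\theta(q)=-1,\quad\theta(g_j)=1,\tag{1}$$
in which every element of $T$ occurs once. Put $C_0=C\cap\ker\theta$. A chain of subgroups from $C_0$ down to $V$, with all indices 2, gives $C_0=\{1,c_1\}\cdots\{1,c_r\}V$ without repetition.

If $C=C_0$, use $T=\{1,s\}C_0\{1,t\}$. Otherwise choose $q\in C\setminus C_0$. Multiply $s$ and $t$ by elements of $C$ so that $\theta(s)=-1$ and $\theta(t)=1$, and use $T=\{1,s\}\{1,t\}C_0\{1,q\}$. This gives (1).

Now work in $\mathbb Q[E]/(1+z)$ and put $e=(1+a)/2$. This idempotent commutes with every $g_j$, while $pep^{-1}=qeq^{-1}=1-e$. As in the Golay–Rudin–Shapiro construction [7], put
$$H=\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad W=H\begin{pmatrix}1&0\\0&g_1\end{pmatrix}H\cdots H\begin{pmatrix}1&0\\0&g_n\end{pmatrix}H .$$
Then $WW^*=2^{n+1}I$, where $*$ includes transposition. Each entry of $W$ is a signed sum in which every element of $\{1,g_1\}\cdots\{1,g_n\}$ occurs once. By (1), the element
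$$h=2\begin{pmatrix}1&p\end{pmatrix}W\,e\begin{pmatrix}1\\q\end{pmatrix}$$
equals $\widehat S$ for a set $S$ with $T=S\sqcup zS$.

Since $eq^{\pm1}e=0$, we have $e\begin{pmatrix}1&q^{-1}\\q&1\end{pmatrix}e=eI$. Therefore
$$hh^*=4\cdot2^{n+1}\,(e+pep^{-1})=2^{n+3}=|S|.\qquad\square$$

For the rest of this section, fix $G$ of order $4^m$. A set $T\subseteq G$ **carries** a central idempotent $f\in\mathbb Q[G]$ if some $h$, with coefficients $\pm1$ on $T$ and $0$ elsewhere, satisfies $hh^*=4^mf$.

This equation gives $h(1-f)\,(h(1-f))^*=0$, so $h=hf$. It follows that *if disjoint sets carry orthogonal idempotents, then their union carries the sum*. Our goal is to show that $G$ carries $1$.

For $N\trianglelefteq G$ put $e_N=\widehat N/|N|$. For a central involution $z$ of $G/N$ put $f(N,z)=e_N(1-z)/2$.

**Lemma 5.** *If $T\subseteq G/N$ is $z$-flat and has density $|T|/|G/N|=1/(2|N|)$, then its preimage in $G$ carries $f(N,z)$.*

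*Proof.* Take $h=\widehat N(1-z)\widehat S$. Then $hh^*=4|N|^2|S|\,f(N,z)=4^mf(N,z)$. $\square$

The next lemma is the argument of Turyn and Dillon. Its equality case will be used in our construction.

**Lemma 6.** *Let $G/L$ be cyclic or dihedral of order at least 8, with central involution $z$, and put $e=f(L,z)$. Suppose that $h$ has coefficients in $\{0,\pm1\}$ and $hh^*e=4^me$. Then $2|L|\ge2^m$. If equality holds, then the support of $he$ is a single coset of $\langle L,z\rangle$, and $h$ agrees with $he$ on that coset.*

*Proof.* Suppose first that $G/L$ is cyclic. Then $\mathbb Z[G]e\cong\mathbb Z[\xi]$ for a root of unity $\xi$ of 2-power order. There is only one prime above 2 in this ring, so $\alpha\bar\alpha=4^m$ implies that $\alpha/2^m$ is integral. All conjugates of $\alpha/2^m$ have modulus 1, so it is a power of $\xi$ by Kronecker's theorem.

If $G/L$ is dihedral, write $he=\alpha+\beta s$ with $\alpha,\beta\in\mathbb Z[\xi]$ and $s$ a reflection. Then $4^m=\alpha\bar\alpha+\beta\bar\beta+2\alpha\beta s$. So $\alpha=0$ or $\beta=0$, and the same argument applies.

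In both cases $he=2^mge$ for some $g\in G$. The coefficient of $g$ in $he$ is therefore $2^m/(2|L|)$. It is also the average of the coefficients of $h$ on $gL$ and the negatives of those on $gzL$. Both assertions follow. $\square$

Lemma 6 proves the necessity in Theorem 1.

## 3. Groups of large exponent

Call a group $\Gamma$ of exponent $2^k$ **long** if $4|\Gamma|\le4^k$. Any two cyclic subgroups of order $2^k$ then have at least four elements in common. So they all contain the same subgroup $\langle w\rangle$ of order 4, and this subgroup is normal. Put
$$\zeta=w^2,\qquad\Gamma^+=C_\Gamma(w),\qquad|\Gamma^+|=2^{k+i},\qquad|\Gamma|=2^{\ell+i}.$$
Thus $\ell=k$ if $\Gamma=\Gamma^+$, and $\ell=k+1$ otherwise. Also $k-i\ge2$. We write $\zeta(\Gamma)$, $i(\Gamma)$, $\ell(\Gamma)$ when the group must be named.

**Lemma 7.** *A long group $\Gamma$ has normal subgroups $1=K_0<K_1<\dots<K_i\le\Gamma^+$ with the following properties.*

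1. *Each $K_j/K_{j-1}$ is a four-group, and $\zeta\in K_1$ if $i\ge1$.*
2. *$\Gamma^+/K_i$ is cyclic. If $\Gamma\ne\Gamma^+$, then $\Gamma/K_i$ is of maximal class.*
3. *Every $g\in\Gamma^+\setminus K_i$ satisfies $o(g)=2^i\,o(gK_i)$ and $\zeta\in\langle g\rangle$.*

*Proof.* If $\Gamma$ has no normal four-subgroup, then (G2) shows that $\Gamma^+$ is cyclic, and the statement holds with $i=0$.

Otherwise $k\ge3$. Choose a normal four-subgroup $K_1\ni\zeta$. Since $w$ is a square, $K_1\le\Gamma^+$. Every cyclic subgroup of order $2^k$ meets $K_1$ in $\langle\zeta\rangle$. Hence $\bar\Gamma=\Gamma/K_1$ has exponent $2^{k-1}$ and is long.

In a cyclic subgroup of order $2^k$ choose $y$ with $y^2=w$. Then $yK_1$ plays the role of $w$ in $\bar\Gamma$, so for each $g\in\Gamma$ we have $y^g\in y^\varepsilon K_1$ with $\varepsilon=\pm1$. If $k\ge4$, then $y$ is a square and centralizes $K_1$. If $k=3$, then $|\Gamma|=16$, so $\langle y\rangle$ is normal and $y^g\in y^\varepsilon\langle\zeta\rangle$. In either case squaring gives $w^g=w^\varepsilon$. Therefore $\bar\Gamma^+=\Gamma^+/K_1$ and $i(\bar\Gamma)=i-1$.

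Apply induction to $\bar\Gamma$ and take preimages. This gives (1) and (2). For (3), put $r=2^{i-1}o(gK_i)$. By induction $g^{r/2}\in wK_1$, and hence $g^r=\zeta$. $\square$

Note that $\exp K_j\le2^j$. For $1\le n\le\ell-i$ define
$$A_n(\Gamma)=\{g\in\Gamma^+:\ g^{2^{\ell-n}}=1\}.$$
By Lemma 7, this is the preimage of the subgroup of order $2^{\ell-i-n}$ in $\Gamma^+/K_i$. So it is a normal subgroup of $\Gamma$ of index $2^n$. Moreover,
$$\Gamma/A_n(\Gamma)\text{ is cyclic or dihedral whenever }3\le n<\ell-i.\tag{2}$$

**Lemma 8.** *Let $\Gamma$ be long.*

*(a) We have $\exp\,(\Gamma^+)'\le2^i$. If $\Gamma\neq\Gamma^+$, then $\exp\Gamma'\ge2^{k-1}$.*

*(b) The derived subgroup of $A_{\ell-i-1}(\Gamma)$ has exponent at most $2^{i-1}$.*

*(c) Let $b\ne\zeta$ be a central involution. Then $\Gamma/\langle b\rangle$ is long, with parameters $k,\ell,i-1$, and its distinguished involution is the image of $\zeta$. Also $A_n(\Gamma/\langle b\rangle)=A_n(\Gamma)/\langle b\rangle$ for $n\le\ell-i$.*

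*(d) The group $\Gamma/\langle\zeta\rangle$ has exponent $2^{k-1}$. For $n<\ell-i$, the group $A_n(\Gamma)/\langle\zeta\rangle$ has exponent at most $2^{\ell-n-1}$. If $\Gamma/\langle\zeta\rangle$ is long, then its parameters are $k-1,\ell-1,i$, and $A_n(\Gamma/\langle\zeta\rangle)=A_n(\Gamma)/\langle\zeta\rangle$ for these $n$.*

*Proof.* (a) We have $(\Gamma^+)'\le K_i$. If $\Gamma\ne\Gamma^+$, then $\Gamma'K_i/K_i$ is cyclic of order $2^{k-i-1}>1$, and Lemma 7(3) applies.

(b) This is clear if $i=0$. Otherwise $A_{\ell-i-1}/K_{i-1}$ is generated by the normal four-group $K_i/K_{i-1}$ and one square, so it is abelian.

(c) Cyclic subgroups of order $2^k$ embed in the quotient, so $(\Gamma/\langle b\rangle)^+=\Gamma^+/\langle b\rangle$. By Lemma 7(3), $b\in K_i$. The group $A_n(\Gamma)/\langle b\rangle$ is contained in $A_n(\Gamma/\langle b\rangle)$, and both have index $2^n$.

(d) The statements about exponents follow from Lemma 7(3). If the quotient is long, take $y$ as in the proof of Lemma 7. Then $y^g\in y^\varepsilon\langle\zeta\rangle$ implies $w^g=w^\varepsilon$, so $(\Gamma/\langle\zeta\rangle)^+=\Gamma^+/\langle\zeta\rangle$. Now compare indices as in (c). $\square$

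**Lemma 9.** *Let $E$ have exponent $2^k$ and order $2^{k+r}$, where $1\le r<k$. Suppose that $Z(E)$ is noncyclic and $\exp E'\le2^{k-2}$. Then $M=\{g\in E:g^{2^r}=1\}$ is a subgroup of order $4^r$, and $\exp M'\le2^{r-2}$.*

*Proof.* Let $X$ be a cyclic subgroup of order $2^k$. There are at least two central involutions $b\notin X$. For each of them, $\Gamma=E/\langle b\rangle$ is long. Lemma 8(a) gives $\Gamma=\Gamma^+$, so $\ell=k$ and $i=r-1$. The preimage of $A_{k-r}(\Gamma)$ is the subgroup
$$M_b=\{g\in E:g^{2^r}\in\langle b\rangle\},$$
of order $4^r$.

If $g^{2^r}=b$, then $\langle g\rangle\cap X=1$ and $|\langle g\rangle X|=2^{r+1+k}>|E|$, which is impossible. Hence $M_b=M$. By Lemma 8(b), $(M/\langle b\rangle)'$ has exponent at most $2^{r-2}$. Since $M$ embeds in the product of two such quotients, the same holds for $M'$. $\square$

## 4. Groups of small exponent

**Lemma 10.** *Let $c\ge2$.*

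*(a) A group of order $4^c$ has a subgroup $M$ of index 2 with $\exp M'\le2^{c-2}$.*

*(b) Let $E$ have order $2^{2c+1}$ and a central four-subgroup $V$. Then $E$ has a subgroup $M\ge V$ of index 2 with $\exp M'\le2^{c-2}$.*

*Proof.* (a) The case $c=2$ is (G3). For $c>2$, apply induction to the quotient by a normal four-subgroup and take the preimage. If there is no normal four-subgroup, (G2) gives a cyclic subgroup of index 2.

(b) Let $c=2$. If $E/V$ has a cyclic subgroup of order 4, its preimage is abelian. Otherwise $E/V\cong\mathbb F_2^3$, and commutation defines a linear map $\Lambda^2\mathbb F_2^3\to V$. Its kernel is nonzero, and every element of $\Lambda^2\mathbb F_2^3$ is decomposable. So again there is an abelian subgroup of index 2 containing $V$.

Let $c\ge3$. If $E/V$ has noncyclic centre, apply induction to $E/V$ and take the preimage. Otherwise let $uV$ be its unique central involution, and put $U=\langle u,V\rangle$. This is an abelian normal subgroup of order 8. If $u^2=1$, then $U$ has exponent 2, and we apply (a) to $E/U$.

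So assume $u^2\ne1$. Put $C=C_E(U)$. This subgroup is normal, and $|E:C|\le4$ because all conjugates of $u$ lie in $uV$. We claim that $C/V$ is cyclic.

Suppose not. Choose $Y\trianglelefteq E$ minimal such that $V\le Y\le C$ and $Y/V$ is noncyclic. Then $U\le Y$, and $Y/V$ has a cyclic subgroup of index 2. By (G1) and minimality there are two cases.

* *$Y/V$ is a four-group.* Then $Y=\langle y,U\rangle$ is abelian. Since $Y/V$ is not central in $E/V$, we have $y^g\in yuV$ for some $g$. But $y^2\in V$ is central, so $y^2=(y^g)^2=y^2u^2$.
* *$Y/V$ is of maximal class.* A nonabelian subgroup of order 8 with centre $U/V$ gives $x,y\in C$ with $[x,y]\in uV$ and $x^2\in U$. Since $U\le Z(C)$, we get $1=[x^2,y]=[x,y]^2=u^2$.

Both cases contradict $u^2\ne1$. Hence $C/V$ is cyclic, and $C$ is abelian.

Since $|C/V|\ge8$, there is $y\in C$ with $o(yV)=4$, and then $U=\langle y^2,V\rangle$. Every conjugate of $y$ lies in $y^{\pm1}V$, so every conjugate of $y^2$ is $y^{\pm2}$. Thus $|E:C|\le2$, and we can take $V\le M\le C$. $\square$

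**Proposition 11.** *Let $|E|=2^{2c+1}$ with $c\ge0$, and suppose that*
$$\exp E\le2^c,\qquad\text{or}\qquad\exp E\le2^{c+1}\ \text{ and }\ \exp E'\le2^{c-1}.\tag{$*_c$}$$
*Then $E$ is $z$-flat for every central involution $z$.*

*Proof.* We use induction on $c$. For $c=0$ take $S=\{1\}$. Let $c\ge1$.

*Suppose that $Z(E)$ is noncyclic.* Choose a central four-subgroup $V=\langle z,a\rangle$. There is a subgroup $M\ge V$ of index 2 with
$$\exp M\le2^c,\qquad\exp M'\le2^{c-2}.$$
Indeed, for $c=1$ take $M=V$. For $c\ge2$ use Lemma 10(b) if $\exp E\le2^c$, and Lemma 9 with $(k,r)=(c+1,c)$ otherwise.

Both $M/\langle a\rangle$ and $M/\langle az\rangle$ have order $2^{2c-1}$ and satisfy $(*_{c-1})$, so they are $z$-flat. Apply Lemma 3 to the two cosets of $M$.

*Suppose that $Z(E)$ is cyclic.* Then $c\ge2$, because $(*_1)$ forces $E$ to be abelian and noncyclic. Since $\exp E<|E|/2$, fact (G2) gives a normal four-subgroup $V\ni z$. It is noncentral.

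The group $E/V$ is not cyclic. For if $E=V\langle x\rangle$, then $o(x)\le2^{c+1}\le|E/V|$ gives $\langle x\rangle\cap V=1$. The noncyclic group $\langle x^2\rangle\times\langle z\rangle$ would then be central.

Hence there is a normal subgroup $C$ with $V\le C\le C_E(V)$ such that $E/C$ is a four-group. Let $s,t$ represent the two cosets of $C$ outside $C_E(V)$. By Lemma 4, $E=\{1,s,t,st\}C$ is $z$-flat. $\square$

**Corollary 12.** *If a group $F$ of order $4^c$ satisfies $(*_c)$, then some $h\in\mathbb Z[F]$ with all coefficients $\pm1$ satisfies $hh^*=|F|$.*

*Proof.* Apply Proposition 11 to $F\times\langle z\rangle$. $\square$

## 5. Tiles

Let $D$ be cyclic or dihedral of order at least 8. A **tile** in $D$ is a set of four distinct elements $g\{1,s,t,st\}$, where

* each of $s$ and $t$ generates $D$, if $D$ is cyclic;
* $s$ and $t$ are reflections that together generate $D$, if $D$ is dihedral.

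**Lemma 13.**

*(a) Let $\widetilde D\to D$ be a surjection of cyclic or dihedral groups with kernel of order 2. The preimage of a tile is a disjoint union of two tiles.*

*(b) If $|D|=2^{J+2}$, then $D=T_0\sqcup\dots\sqcup T_{J-1}\sqcup U$, where $|U|=4$ and $T_j$ is the preimage of a tile in the quotient of order $2^{j+3}$.*

*(c) Let $V\ni z$ be a noncentral normal four-subgroup of $E$. Let $V\le C\trianglelefteq E$ with $E/C=D$. Then the preimage in $E$ of any tile is $z$-flat.*

*Proof.* (a) Lifts of $g,s,t$ define one tile. The other is its translate by the nontrivial element of the kernel.

(b) The dihedral group of order 8 is the disjoint union of a tile and its translate by the central involution. For larger dihedral groups, repeatedly lift one of the last two tiles and split it by (a).

In the cyclic case put $U_n=\{0,2^{n-1},1,-1\}\subseteq\mathbb Z/2^n$. Then $U_2=\mathbb Z/4$. For $n\ge2$, the preimage of $U_n$ in $\mathbb Z/2^{n+1}$ is the disjoint union of $U_{n+1}$ and the tile
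$$\{\pm2^{n-1},\,2^n\pm1\}=2^{n-1}+\{0,\,2^{n-1}+1\}+\{0,\,2^{n-1}-1\}.$$
Iterate, and take $U=U_{J+2}$.

(c) We may assume $g=1$. Lemma 4 applies directly unless $\theta$ factors through $D$, the group $D$ is dihedral, and $\theta(s)\ne\theta(t)$. In that case $\theta(st)=-1$. In $D$ we have
$$\{1,s,t,st\}=\{1,s\}\{1,st\}=\{1,st\}\{1,t\}.$$
So Lemma 4 applies to one of the pairs $(s,st)$ and $(st,t)$. $\square$

## 6. Proof of Theorem 1

Necessity was proved in Lemma 6. Suppose that $|G|=4^m$ and that $G$ has no cyclic or dihedral quotient of order $2^{m+2}$. Then it has none of larger order either. Let $\exp G=2^k$.

### Step 1. Reductions

If $k\le m$, Corollary 12 applies. Otherwise $G$ is long, with $\ell+i=2m$ and $\ell\ge m+1$.

If $\ell=m+1$, then $G=G^+$ and $i=m-1$. So $G$ satisfies $(*_m)$ by Lemma 8(a), and Corollary 12 applies again. We may therefore assume
$$J:=\ell-m-1\ge1,\qquad\text{so that}\qquad m=i+J+1.$$

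If $i=0$, then $G$ is cyclic or of maximal class. Our hypothesis forces it to be quaternion or semidihedral of order 16. It has a quaternion subgroup $Q=\langle u,v\rangle$ of order 8, which is $\zeta$-flat with $S=\{1,u,v,uv\}$. So $Q$ carries $(1-\zeta)/2$. The other coset $gQ$ carries $(1+\zeta)/2$, through the element $g(1+\zeta)(1+u+v-uv)$.

From now on assume $i\ge1$.

### Step 2. Partitions of $1$ and of $G$

Define $Z_0=1$, $G_j=G/Z_j$, and $Z_{j+1}/Z_j=\langle\zeta(G_j)\rangle$ for $j<J$. To see that this makes sense, note inductively from Lemma 8(d) that $G_j$ has exponent $2^{k-j}$ and order $2^{2m-j}$. It is long for $j<J$, because $2(k-m)\ge2J\ge j+2$.

We have $\ell-i=2J+2$. So for $j<J$, Lemma 8(d) also gives
$$\ell(G_j)=\ell-j\ge m+2,\qquad i(G_j)=i,\qquad A_n(G_j)=A_n(G)/Z_j\quad(n\le J+2).$$

There is an orthogonal decomposition
$$1=\sum_{j=0}^{J-1}f\bigl(Z_j,\zeta(G_j)\bigr)+e_{Z_J}.\tag{3}$$
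By (2), Lemma 13(b) applies to $G/A_{J+2}(G)$. Taking preimages gives
$$G=T_0\sqcup\dots\sqcup T_{J-1}\sqcup U.\tag{4}$$
Here $T_j$ is the preimage of a tile in $G_j/A_{j+3}(G_j)$, and $U$ is a union of four cosets of $A_{J+2}(G)$.

### Step 3. The set $U$ carries $e_{Z_J}$

In this step let $\Gamma=G_{J-1}$, and let $w,\zeta,K_1$ refer to $\Gamma$. Put
$$E=\Gamma^+/\langle\zeta\rangle,\qquad A=A_{J+2}(\Gamma)/\langle\zeta\rangle,\qquad B=K_1\langle w\rangle/\langle\zeta\rangle .$$
The group $B\le E$ is the product of two distinct normal subgroups of $G_J$ of order 2. So it is a central four-subgroup of $G_J$.

The group $E$ has exponent $2^{k-J}$ and order $2^{k-J+i}$. Also $\exp E'\le2^i$ and $k-J\ge m\ge i+2$. Thus Lemma 9 applies with $r=i$. The subgroup $A$ has order $4^i$, and it has exponent at most $2^i$ by Lemma 8(d). So $A$ is the subgroup $M$ of Lemma 9. In particular,
$$B\le A,\qquad\exp A'\le2^{i-2}.$$
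Every quotient of $A$ therefore satisfies $(*_{i-1})$.

Let $\widetilde B$ be the preimage of $B$ in $G$. For each of the three involutions $b\in B$, let $N_b$ be the preimage of $\langle b\rangle$. Then
$$e_{Z_J}=e_{\widetilde B}+\sum_b\,(e_{N_b}-e_{\widetilde B}).$$

By Proposition 11, $A/\langle b\rangle$ is flat with respect to the involution of $B/\langle b\rangle$. Its density in $G/N_b$ is $2^{-J-2}=1/(2|N_b|)$. By Lemma 5, every coset of $A_{J+2}(G)$ carries $e_{N_b}-e_{\widetilde B}$.

Corollary 12 gives a $\pm1$ element $h_0\in\mathbb Z[A/B]$ with $h_0h_0^*=4^{i-1}$. Its pullback $h$ to $A_{J+2}(G)$ satisfies
$$hh^*=|\widetilde B|^2\,4^{i-1}e_{\widetilde B}=4^me_{\widetilde B}.$$
So every coset also carries $e_{\widetilde B}$. Assigning one of the four cosets in $U$ to each of the four idempotents completes this step.

### Step 4. Subdividing the sets $T_j$

Call $N\trianglelefteq G$ a **node** if $\Gamma=G/N$ is long, $\ell(\Gamma)\ge m+2$ and $i(\Gamma)\ge1$. Put $f_N=f(N,\zeta(\Gamma))$ and define $n$ by $2^n=8|N|$. Since $\ell(\Gamma)+i(\Gamma)+n-3=2m$, we have
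$$\ell(\Gamma)-i(\Gamma)\ge n+1.$$
By (2), $\Gamma/A_n(\Gamma)$ is cyclic or dihedral. A **region** for $N$ is the preimage in $G$ of a tile in this group. It has density $1/(2|N|)$.

For $j<J$, the subgroup $Z_j$ is a node with region $T_j$.

Given a node $N$ with region $T$, let $V$ be the subgroup $K_1$ of $\Gamma=G/N$. Then $V\le A_{n+1}(\Gamma)$.

* **If $V$ is noncentral**, then $T$ carries $f_N$, by Lemmas 13(c) and 5.

If $V=\langle\zeta,a\rangle$ is central, let $N_1,N_2$ be the preimages in $G$ of $\langle a\rangle$ and $\langle a\zeta\rangle$. Then $f_N=f(N_1,\zeta)+f(N_2,\zeta)$ is an orthogonal decomposition.

* **If $V$ is central and $i(\Gamma)\ge2$**, then $N_1$ and $N_2$ are nodes, by Lemma 8(c). By the same lemma, their regions both come from tiles in $\Gamma/A_{n+1}(\Gamma)$, which is therefore cyclic or dihedral. Lemma 13(a) splits $T$ into a region for $N_1$ and a region for $N_2$. Replace $N$ by these two nodes.
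* **If $V$ is central and $i(\Gamma)=1$**, call $N$ **exceptional**.

Each replacement lowers $i$, so the process ends. We have now refined (3) and (4) so that every part of $G$ carries its idempotent, except possibly the regions of exceptional nodes.

### Step 5. Exceptional nodes

Let $P$ be the union of the parts already treated, including $U$. It carries the sum $f$ of their idempotents, and $fe_{Z_J}=e_{Z_J}$. Let $N$ be an untreated exceptional node, with region $T$.

We show that $P\cup T$ carries $f+f_N$. Repeating this for each exceptional node proves the theorem.

**Structure of the node.** Keep the notation of Step 4, and write $f_\nu=f(N_\nu,\zeta)$ for $\nu=1,2$. By Lemmas 8(c) and 7, each $G/N_\nu$ is cyclic or of maximal class, of order $2^{\ell(\Gamma)}\ge2^{m+2}$. Our hypothesis forces it to be quaternion or semidihedral. Its central quotient $\Gamma/V$ is dihedral, so the hypothesis also gives $\ell(\Gamma)=m+2$. Consequently
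$$|N|=2^{m-3},\qquad n=m\ge3,\qquad A_n(\Gamma)=V\langle w\rangle .$$

Let $L$ and $C$ be the preimages in $G$ of $V$ and $A_n(\Gamma)$. Then $|L|=2^{m-1}$, and $G/L$ is dihedral with centre $C/L$. Put $e=e_L-e_C$. By Lemma 5, every single coset of $C$ carries $e$.

The replacements in Step 4 preserve $\ell$ and the image of $\zeta$. So $N$ descends from $Z_{J-1}$, and $L\ge Z_J$. Hence $e\,e_{Z_J}=e$, and therefore $ef=e$.

Let $g\{1,s,t,st\}\subseteq G/C$ be the tile defining $T$. Let $\pi:G\to\{1,\bar s,\bar t,\bar s\bar t\}$ be the map onto the abelianization of the dihedral group $G/C$. Then $T$ consists of four cosets of $C$, one in each fibre of $\pi$.

**Sets that carry $f_\nu$.** Since $G/N_\nu$ is quaternion or semidihedral, there is $\sigma_\nu\in\{\bar s,\bar t\}$ such that every $y\in\pi^{-1}(\sigma_\nu)$ satisfies $y^2=\zeta$ and $w^y=w^{-1}$ in $G/N_\nu$. There $\langle w,y\rangle$ is a quaternion group of order 8, so it is $\zeta$-flat. Its density is $2^{1-m}=1/(2|N_\nu|)$. By Lemma 5,
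$$g_1C\cup g_2C\ \text{ carries }f_\nu\ \text{ whenever }\ \pi(g_1^{-1}g_2)=\sigma_\nu.\tag{5}$$

If $\sigma_1=\sigma_2$, the four cosets in $T$ form two pairs as in (5). Then $T$ carries $f_1+f_2=f_N$, and we are done.

**An exchange when $\sigma_1\ne\sigma_2$.** Let $h$ witness that $P$ carries $f$. Then $hh^*e=4^me$ and $2|L|=2^m$. By the equality case of Lemma 6, $he$ is the restriction of $h$ to a single coset $g_0C\subseteq P$. Thus $h(1-e)$ witnesses that $P\setminus g_0C$ carries $f-e$.

Put $\rho=\pi(g_0)$. The five cosets in $T\cup g_0C$ have images
$$\rho,\quad\rho\sigma_1,\qquad\rho,\quad\rho\sigma_2,\qquad\rho\sigma_1\sigma_2 .$$
By (5), the first two carry $f_1$ and the next two carry $f_2$. The last carries $e$. Hence $P\cup T$ carries
$$(f-e)+f_1+f_2+e=f+f_N .$$

After all exceptional nodes have been treated, $G$ carries $1$. So $G$ contains a Hadamard difference set. $\blacksquare$

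Corollary 2 follows from Theorem 1 and Mann's theorem.

### Example

The modular group $\langle x,y\mid x^{32}=y^2=1,\ yxy=x^{17}\rangle$ was the last group of order 64 to be settled [12]. Here $m=3$, $i=J=1$ and $A_3=\langle x^8,y\rangle$. Put $g=x^8$. The tile $\{0,1,3,4\}\subset\mathbb Z/8$ and its complement give
$$\begin{aligned}h={}&(1-x^{16})\bigl[(1+g)(1+y)+x(1-g)(1+y)+(1-g)(1+y)x^3+x(1+g)(1+y)x^3\bigr]\\&+(1+x^{16})\bigl[x^2(1+g)(1+y)+x^5(1+g)(1-y)+x^6(1-g)(1+y)+x^7(1-g)(1-y)\bigr].\end{aligned}$$
The first line comes from Lemma 4 and the second from Step 3. All 64 coefficients are $\pm1$, and $hh^*=64$.
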